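# The Complexity of Planar Point Location on the Word RAM

Claude

*Autonomous unpublished manuscript*

## Abstract

Chan and Pătraşcu showed that planar point location on the word RAM can be solved with linear space and query time $O(\log n/\log\log n)$, and asked whether this can be improved. We prove that, as a function of $n$, it cannot. The lower bound holds in the cell-probe model, with polynomial space and two-sided error, for every word size $w\ge\log^3 n$. It also holds for exact planar nearest neighbor search and for point-in-polygon queries. For $w=\Theta(\log n)$ and near-linear space we prove the bound $\Omega((\log n/\log\log n)^{1/3})$, exponentially larger than the previous $\Omega(\log\log n)$.

We also show that the offline problem is exponentially easier. It takes $(\log\log n)^{O(1)}$ time per point, improving Chan and Pătraşcu's $2^{O(\sqrt{\log\log n})}$. Hence three-dimensional convex hulls can be computed in $n(\log\log n)^{O(1)}$ expected time.

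## 1. Introduction

Coordinates are $w$-bit integers, where $w$ is the word size. Logarithms are binary. We consider three static problems on inputs of size at most $n$.

- **Slab point location.** Store disjoint segments spanning a vertical slab. Report the segment immediately below a query point. This is a special case of planar point location.
- **Point in polygon.** Store a simple polygon. Decide whether it contains a query point.
- **Nearest neighbor.** Store points in the plane. Report the one closest to a query point in Euclidean distance.

### Previous results

Chan and Pătraşcu [CP1] solve planar point location, and hence all three problems, with linear space and query time
$$O\Big(\min\Big\{\frac{\log n}{\log\log n},\ \sqrt{\frac{w}{\log w}}\Big\}\Big).$$
Their sequel [CP2] ends by asking whether these bounds can be improved or stronger lower bounds proved.

To our knowledge, the best previous lower bounds are those inherited from one-dimensional predecessor search [BF, SV, PT]. They reach $\Omega(\sqrt{\log n/\log\log n})$ for a suitable word size. They never exceed $O(\log w)$, and because of fusion trees [FW] they never exceed $O(1+\log_w n)$. Some planar problems are indeed this easy: orthogonal point location takes $O(\log w)$ time [Cha], and membership in a convex polygon takes $\Theta(\log w/\log\log w)$ time with polynomial space [Chz].

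For locating $n$ points offline among $m$ segments, the best previous bound is $n\,2^{O(\sqrt{\log\log m})}+O(m)$ [CP2]. It gives expected time $n\,2^{O(\sqrt{\log\log n})}$ for three-dimensional convex hulls. Buchin and Mulzer [BM] compute planar Delaunay triangulations faster, but their method does not cover these two problems.

### New results

A cell-probe data structure has $S$ cells of $bw$ bits each. The word RAM corresponds to $b=1$, and larger $b$ models external memory. Only the adaptive probes made by a query are counted. Preprocessing and queries may share random bits. For each input and query, the answer must be correct with probability at least $2/3$.

**Theorem 1.** There is an absolute constant $C$ with the following property. Let $t,b\ge1$ be integers, $S\ge n$ and $w\ge4\log n$. If
$$n\ge(2tb)^{Ct}\qquad\text{and}\qquad w\ge Ct^2\big(t\log(2tb)+\log(S/n)\big),$$
then none of the three problems has a data structure with $S$ cells of $bw$ bits and $t$ probes per query.

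Substituting parameters gives the following.

**Corollary 2.** For each of the three problems:

1. With polynomial space and any $w\ge\log^3n$, the optimal word RAM query time is $\Theta(\log n/\log\log n)$.
2. With $w\ge4\log n$ and at most $n2^{w^{1/3}}$ words of space, the query time is $\Omega(\min\{\log n/\log\log n,\ (w/\log w)^{1/3}\})$.
3. With polynomial space, $w\ge\log^3n$ and cells of $b\le n$ words, the optimal number of probes is $\Theta(\log n/\log(b\log n))$.

The matching upper bounds come from [CP1] and from the $O(\log_b n)$ external-memory structure of [GTVV]. Part 1 holds however large $w$ is, so the $O(1+\log_w n)$ bound of fusion trees has no planar analogue.

Our second theorem uses the word RAM with standard arithmetic, shifts and bitwise operations.

**Theorem 3.** Given $m$ sorted non-crossing segments spanning a slab and $n$ points in the slab, all with $O(w)$-bit rational coordinates, we can locate all the points deterministically in time $O(n(\log\log m)^3+m)$.

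The reductions of [CP1], summarized in [CP2, §1.2], reduce several problems to the offline slab problem with at most $(\log\log n)^{O(1)}$ overhead. General offline planar point location therefore takes time $n(\log\log n)^{O(1)}$ on inputs of total size $n$. Three-dimensional convex hulls take the same expected time. Reporting all $K$ intersections among $n$ segments takes expected time $n(\log\log n)^{O(1)}+O(K)$.

### Outline of the lower bound

The hard instance is a hierarchy of thin bundles of lines. Each bundle receives a random tilt and shift, much larger than the spacing between its sub-bundles. We show that a bounded function of the query, chosen without knowing this perturbation, has nearly the same average on every sub-bundle. A counting argument then shows that each probe lets the algorithm descend essentially one level.

The analytic step is the classical half-derivative smoothing of the Radon transform (see [Nat]). The induction follows the pattern of round elimination [MNSW, SV]. To handle small $w$, we borrow the idea of sampling cells across many subproblems from [PT] and [PTW]. We prove everything that the lower bound uses.

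## 2. The hard distribution

Assume the hypotheses of Theorem 1, with $C$ sufficiently large. Set
$$T=t+1,\qquad \varepsilon=\frac1{100T},\qquad B=10^9\,bT^4,\qquad R=2^{w/(8T)}.$$
Let $k$ be the largest multiple of $100T$ with $kB^{T+1}\le n/8$, and let $r=\lceil S/k\rceil$.

The hypothesis on $n$ gives $k\ge100T$, and so $k\ge n/(16B^{T+1})$. Thus $r\ge B^{T+1}$ and $\log r=O(t\log(2tb)+\log(S/n))$. The hypothesis on $w$ now gives
$$R\ge r^{6000T}. \tag{1}$$

Take a forest of $kB$ complete $B$-ary trees with levels $0,\dots,T$. Level $i$ has $N_i=kB^{i+1}$ nodes, and there are $N=N_T\le n/8$ leaves. The children of $u$ are written $uc$, for $0\le c<B$.

Each internal node $u$ gets an independent uniform *label* $(\alpha_u,\beta_u)\in[0,1]^2$. Each node also gets a line. Root number $j$, for $0\le j<kB$, has the line $y=10j$. If $u$ is at level $i$, then
$$\ell_{uc}(x)=\ell_u(x)+R^{-i}(\alpha_ux+\beta_u)+10cR^{-i-1}.$$

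Since $\sum_{j\ge i}(2+10B/R)R^{-j}\le3R^{-i}$, we have:

> **(∗)** If $u$ is at level $i$ and $v$ is in its subtree, then the two coefficients of $\ell_v-\ell_u$ are nonnegative and sum to at most $3R^{-i}$.

Consecutive siblings at level $i$ differ by $10R^{-i}$, and consecutive roots by $10$. So over $0\le x\le1$ the leaf lines appear in lexicographic order, with vertical gaps of at least $7R^{-T}$.

The query distribution $\mu$ chooses a uniform leaf $v$ and a uniform $x\in[0,1]$, and returns $q=(x,\ell_v(x))$. Let $\mu_u$ be $\mu$ conditioned on $v$ being in the subtree of $u$, and write $\mu_u(f)=\int f\,d\mu_u$. The desired answer is $\chi(q)=(-1)^c$, where $v$ is child $c$ of its parent. Since $B$ is even, $\chi$ alternates along the leaf lines.

We work with real coordinates until Section 6. Fix a deterministic query algorithm that takes $q\in[0,1]\times\mathbb R$, makes exactly $t$ probes, and outputs $\pm1$. Its addresses and output are Borel functions of $q$ and the cell contents read so far.

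**Proposition 4.** With probability at least $0.99$ over the labels, the following holds for every possible memory content: the output $o(q)$ satisfies $\int\chi\,o\,d\mu\le0.1$.

Sections 3–5 prove this proposition.

## 3. Smoothing

**Lemma 5.** Let $g:[0,1]\times\mathbb R\to\mathbb R$ be a bounded Borel function with bounded support. Put $G(\alpha,\beta)=\int_0^1g(x,\alpha x+\beta)\,dx$. For all $\sigma,\tau\ge0$,
$$\iint_{\mathbb R^2}|G(\alpha+\sigma,\beta+\tau)-G(\alpha,\beta)|^2\,d\alpha\,d\beta\le4\pi(\sigma+\tau)\|g\|_2^2.$$

*Proof.* Write $e(\theta)=e^{2\pi i\theta}$, and let $\hat g(x,\xi)$ be the Fourier transform of $g$ in its second variable. The Fourier transform in $\beta$ of the difference is
$$\int_0^1\hat g(x,\xi)\,\big(e(\xi(\sigma x+\tau))-1\big)\,e(\xi\alpha x)\,dx.$$
For fixed $\xi\ne0$, this is a Fourier transform in $x$, evaluated at $-\xi\alpha$. By Plancherel's theorem, its squared modulus integrates over $\alpha$ to
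$$\frac1{|\xi|}\int_0^1|\hat g(x,\xi)|^2\,|e(\xi(\sigma x+\tau))-1|^2\,dx.$$
Since $|e(\theta)-1|^2\le4\pi|\theta|$, this is at most $4\pi(\sigma+\tau)\int_0^1|\hat g(x,\xi)|^2dx$. Integrate over $\xi$ and apply Plancherel's theorem again. ∎

Call an internal node $u$ *$f$-balanced* if $|\mu_{uc}(f)-\mu_u(f)|\le1/20$ for every $c$.

**Lemma 6.** Fix a level $i\le t$, all labels outside that level, and a Borel function $f$ with $|f|\le r^t$. For a node $u$ at level $i$, whether $u$ is $f$-balanced depends only on its own label. The probability that it is unbalanced is at most $R^{-1/2}$.

*Proof.* The line $\ell_u$ is fixed, and the lines in its subtree involve no level-$i$ label other than that of $u$. This proves the first claim.

Let $g(x,y)=f(x,\ell_u(x)+R^{-i}y)$ for $0\le y\le3$, and $g=0$ elsewhere. Then $\|g\|_2^2\le3r^{2t}$. By (∗), each leaf $v$ under $u$ has
$$\ell_v(x)=\ell_u(x)+R^{-i}\big((\alpha_u+\sigma_v)x+\beta_u+\tau_v\big),$$
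where $\sigma_v,\tau_v\ge0$ are fixed and $\sigma_v+\tau_v\le10B/R\le1$. Hence $\mu_v(f)=G(\alpha_u+\sigma_v,\beta_u+\tau_v)$.

Apply Lemma 5 and average over the leaves under $uc$. By convexity,
$$\mathbb E\,|\mu_{uc}(f)-G(\alpha_u,\beta_u)|^2\le120\pi Br^{2t}/R.$$
If all $B$ of these differences are at most $1/40$, then $u$ is balanced. By Markov's inequality and (1), this fails with probability at most $10^6B^2r^{2t}/R\le R^{-1/2}$. ∎

## 4. One instance for all cell contents

A *sample* is a function $s:\{1,\dots,S\}\to\{0,1,\dots,r\}$ with at most $7k$ nonzero values. It represents a weighted set of cells. The number of samples is at most $(eS/(7k))^{7k}r^{7k}\le r^{14k}$.

A *history* of length $i\le t$ is a sequence $H=(s_1,M_1,\dots,s_i,M_i)$. Each $s_j$ is a sample, and $M_j$ assigns contents to the cells in its support. As $\log r\le w$, there are at most $2^{21kbwT}$ histories of each length.

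Given $H$ and $q$, simulate the first $i$ probes, answering probe $j$ from $M_j$. If some probe $j$ falls outside the support of $s_j$, put $f_H(q)=0$. Otherwise put
$$f_H(q)=s_1(A_1)\cdots s_i(A_i),$$
where $A_1,\dots,A_i$ are the addresses probed. In the latter case the simulation also determines the next address $A_H(q)$ if $i<t$, or the output $o_H(q)$ if $i=t$.

For a further sample $s$, define
$$f_{H,s}(q)=\begin{cases}f_H(q)\,s(A_H(q))&\text{if }i<t,\\ f_H(q)\,o_H(q)&\text{if }i=t,\end{cases}$$
with value $0$ wherever $f_H=0$. These functions are bounded by $r^t$ in absolute value and do not depend on the labels. For $i<t$, we have $f_{(H,s,M)}=f_{H,s}$ for every $M$.

Set $K=\varepsilon k$ and $J=10^5bT^3$.

**Lemma 7.** With probability at least $0.99$, the labels have the following property. For every history $H$, of length $i$ say, there is a set $E_H$ of at most $JK$ level-$i$ nodes such that, for every sample $s$, fewer than $K$ level-$i$ nodes outside $E_H$ are $f_{H,s}$-unbalanced.

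*Proof.* Suppose no such set exists for $H$. Then we can greedily choose samples $s^1,\dots,s^J$ and disjoint sets $U_1,\dots,U_J$ of $K$ level-$i$ nodes each, so that every node of $U_j$ is $f_{H,s^j}$-unbalanced.

For fixed $H$, samples and sets, condition on the labels outside level $i$. By Lemma 6 the $JK$ events are independent, and they all occur with probability at most $R^{-JK/2}$.

Since $N_i\le kr$, we have $\binom{N_i}{K}\le(300Tr)^K\le r^k$. By (1), the number of choices of samples and sets is at most
$$r^{15kJ}=r^{1500TJK}\le R^{JK/4}.$$
Finally, $\frac14JK\log R\ge31kbwT$. Summing over histories, the failure probability is at most $T\,2^{21kbwT}\,2^{-31kbwT}<0.01$. ∎

## 5. Eliminating the probes

We need to sample the next probed cell without concentrating the query distribution on a few nodes.

**Lemma 8.** Let $(p_{u,A})$ be a finite nonnegative matrix whose columns are indexed by the $S$ addresses. Let $p=(p_u)$ be its vector of row sums and $P$ its total sum. There is a random sample $s$ such that the numbers $p'_u=\sum_As(A)p_{u,A}$ satisfy:

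- **(a)** $1-1/k\le\mathbb E\,s(A)\le1$ for every $A$;
- **(b)** $\mathbb E\|p'\|_2\le\|p\|_2+P/\sqrt k$;
- **(c)** $\mathbb E\max_{|U|\le K}\sum_{u\in U}p'_u\le KP/k+\sqrt K\,\|p\|_2$.

*Proof.* Let $\theta_A$ be the sum of column $A$ divided by $P$, with $\theta_A=0$ if $P=0$. Let $m_A$ be the largest integer in $\{1,\dots,r\}$ with $m_A\theta_A\le1/k$, or $1$ if there is none. Then $1/m_A\le2k\theta_A+1/r$.

Independently for each $A$, let $s_0(A)=m_A$ with probability $1/m_A$, and $s_0(A)=0$ otherwise. The support size of $s_0$ has mean and variance at most $3k$. Put $s=s_0$ if this size is at most $7k$, and $s=0$ otherwise.

Conditioned on $s_0(A)\ne0$, Chebyshev's inequality for the other coordinates shows that $s=0$ with probability at most $3k/(4k)^2\le1/k$. This proves (a).

Since $s\le s_0$, it suffices to prove (b) and (c) for $s_0$. Put $X_{u,A}=s_0(A)p_{u,A}$, so that $p'_u=\sum_AX_{u,A}$. If $m_A>1$, then $X_{u,A}\le m_A\theta_AP\le P/k$. Define
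$$Y_u=(p'_u)^2-\sum_{A:\,m_A>1}X_{u,A}^2\ \ge 0.$$
Each term in the expansion of $Y_u$ is a product of two independent variables or the square of a constant. Hence $\mathbb EY_u\le p_u^2$. Moreover,
$$(p'_u)^2\le Y_u+(P/k)\,p'_u.$$
Summing over $u$ gives $\mathbb E\|p'\|_2^2\le\|p\|_2^2+P^2/k$, which implies (b).

The same inequality gives $p'_u\le P/k+\sqrt{Y_u}$. So any $K$ entries of $p'$ sum to at most $KP/k+(K\sum_uY_u)^{1/2}$. Taking expectations proves (c). ∎

### Proof of Proposition 4

Fix labels as in Lemma 7, and fix any memory content. For $i=0,\dots,t$ we construct a random history $H_i$ and a random set $V_i$ of level-$i$ nodes. Expectations below refer to this construction.

Let $F_i(q)=f_{H_i}(q)$ if the leaf of $q$ lies under a node of $V_i$, and $F_i(q)=0$ otherwise. The *mass* of a level-$i$ node $u$ is $p^{(i)}_u=\mu_u(F_i)/N_i$. The total mass is $P_i=\int F_i\,d\mu$.

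Initially $H_0$ is empty and $V_0$ consists of all roots, so $F_0=1$. For $i<t$, proceed as follows.

1. Draw $s$ by applying Lemma 8 to $p_{u,A}=\mu_u\big(F_i\cdot\mathbf 1[A_{H_i}=A]\big)/N_i$.
2. Form $H_{i+1}$ by appending $s$ and the true contents of its cells to $H_i$.
3. Let $V_{i+1}$ consist of the children of those nodes of $V_i\setminus E_{H_i}$ that are $f_{H_i,s}$-balanced.

For $u\in V_i$ we have $p'_u=\mu_u(f_{H_i,s})/N_i$. If $u$ is kept in step 3, the masses of its children sum to $p'_u$.

Put $\rho=3/\sqrt{kB}$. Our choices of $B$ and $J$ give $\sqrt{2JK}\,\rho\le\varepsilon$. We prove three statements by induction. All three hold for $i=0$.

**(I) $\mathbb EF_i(q)\le1$ for every $q$ in the support of $\mu$.** This follows from Lemma 8(a), because $F_{i+1}(q)\le F_i(q)\,s(A_{H_i}(q))$. In particular, $\mathbb EP_i\le1$.

**(II) $\mathbb E\|p^{(i)}\|_2\le\rho$.** If $uc\in V_{i+1}$, then $u$ is balanced, so $p^{(i+1)}_{uc}\le p'_u/B+1/N_{i+1}$. By Lemma 8(b), and since $\rho\le1/\sqrt k$,
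$$\mathbb E\|p^{(i+1)}\|_2\le\frac{\rho+1/\sqrt k}{\sqrt B}+\frac1{\sqrt{N_{i+1}}}\le\rho.$$

**(III) $\mathbb EP_i\ge1-4i\varepsilon$.** Condition on the first $i$ rounds. This fixes $E_{H_i}$, whose mass is at most $\sqrt{JK}\,\|p^{(i)}\|_2$. Step 3 discards fewer than $K$ other nodes. Lemma 8(a) and (c) therefore bound the conditional expectation of $P_i-P_{i+1}$ by
$$\frac{P_i}k+\sqrt{JK}\,\|p^{(i)}\|_2+\frac{KP_i}k+\sqrt K\,\|p^{(i)}\|_2.$$
By (I) and (II), each of these four terms has expectation at most $\varepsilon$.

To finish, let $f=f_{H_t}o_{H_t}$. Wherever $F_t>0$, the simulation is the true execution, so $o_{H_t}=o$. Thus
$$\int F_t\,\chi\,o\,d\mu=\sum_{u\in V_t}\frac1{N_tB}\sum_{c=0}^{B-1}(-1)^c\mu_{uc}(f).$$
Since $\sum_c(-1)^c=0$, an $f$-balanced node contributes at most $1/(20N_t)$. Any other node contributes at most its mass, and by Lemma 7 there are at most $2JK$ such nodes. The expectation of the integral is therefore at most $1/20+\sqrt{2JK}\,\rho\le1/20+\varepsilon$.

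Using (I) and (III),
$$\int\chi\,o\,d\mu\le\mathbb E\int F_t\,\chi\,o\,d\mu+\int(1-\mathbb EF_t)\,d\mu\le\frac1{20}+\varepsilon+4t\varepsilon<0.1.\qquad∎$$

## 6. Proof of Theorem 1

We encode $\chi$ in each of the three problems. Divide all $y$-coordinates by $40kB$, and list the leaf lines from bottom to top as $\ell_1,\dots,\ell_N$. Their slopes, and their heights over $[0,1]$, lie in $[0,1/4]$. Their vertical gaps are at least
$$\gamma=\frac7{40kBR^T}\ge\frac{2^{-w/8}}n\ge2^{-3w/8}.$$

For $1\le j<N$, let $\lambda_j$ be the angle bisector running between $\ell_j$ and $\ell_{j+1}$, or their midline if they are parallel. Reflection in $\lambda_j$ exchanges these two lines. As a function of $x$, $\lambda_j$ is a convex combination of them with weights in $[1/3,2/3]$. Also put $\lambda_0=\ell_1-\gamma$. Every point of a leaf line inside the slab is then at Euclidean distance at least $\gamma/4$ from every line $\lambda_j$.

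**Slab point location.** Store the parts of $\lambda_0,\dots,\lambda_{N-1}$ inside the slab. A query on $\ell_j$ has answer $\lambda_{j-1}$.

**Point in polygon.** Take the rectangle $[-1,0]\times[-1,1]$. For each odd $j$, attach the part of the slab between $\lambda_{j-1}$ and $\lambda_j$. The result is a simple polygon with $2N+4\le n$ vertices. A query on $\ell_j$ with $0<x<1$ is inside exactly when $j$ is odd.

**Nearest neighbor.** Let $a_1$ be the point of $\ell_1$ with $x=1/2$. Let $a_{j+1}$ be the reflection of $a_j$ in $\lambda_j$. Then $a_j=(x_j,y_j)$ lies on $\ell_j$.

All these sites lie in the slab. Indeed, suppose that $a_1,\dots,a_j$ do. Then each of the first $j$ reflections moves upward, and its horizontal displacement is at most a quarter of its vertical displacement. Hence $\delta=|x_{j+1}-1/2|$ satisfies
$$\delta\le y_{j+1}/4\le(1/4+\delta/4)/4,$$
so $\delta\le1/15$.

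Now let $q$ lie on $\ell_j$ inside the slab. The perpendicular bisector of $a_i$ and $a_{i+1}$ is $\lambda_i$. The point $q$ is above it for $i<j$ and below it for $i\ge j$. So $|q-a_i|^2$ decreases until $i=j$ and increases afterwards. Consecutive values differ by
$$4\operatorname{dist}(a_i,\lambda_i)\operatorname{dist}(q,\lambda_i)\ge\gamma^2/4.$$
Thus $a_j$ is the nearest site, with this margin in squared distance.

**Rounding.** Round all vertices and sites to a grid of spacing $2^{2-w}$. Round the query to a nearest grid point in the open slab, by a fixed rule. After translation and scaling, all coordinates are $w$-bit integers.

Each point moves by $O(2^{-w})$. This is negligible compared with $\gamma^2\ge2^{-3w/4}$, since $w\ge C$. So all the answers above are preserved. When rounding the $j$th segment or site, we also make the last bit of one of its $y$-coordinates equal to $j\bmod2$. The answer then determines $\chi$, whether it is reported by index or by coordinates.

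**Conclusion.** A data structure with $t$ probes would compute $\chi$ with probability at least $2/3$. Fixing its random bits suitably gives a deterministic query algorithm with $\mathbb E\int\chi\,o\,d\mu\ge1/3$, where the expectation is over the labels. Proposition 4 bounds this expectation by $0.1+0.01$, a contradiction. ∎

## 7. The offline algorithm

This section proves Theorem 3, and its notation is independent of the preceding sections.

As in [CP1, CP2], each step reduces either the number of candidate segments or the scale. The new idea is to place both kinds of step in one ternary tree, and to traverse that tree by recursively halving the depth and the precision together. This avoids the constant-factor loss in each bootstrapping round of [CP2].

We use one packing tool, due to Han [Han], in the reversible form of [CP2, Lemma 3].

> **Splitting.** Suppose items are packed $g$ to a word, each with an $L$-bit label in its field. They can be grouped into packed lists by label in $O(\log 2g)$ time per word, plus $2^{O(gL)}$ time. The grouping can be undone in the same time, carrying along modified labels.

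We first obtain the bound $O(n(\log\log m)^2+m^c)$, for an absolute constant $c\ge1$.

### Normalization

Scale the slab to $0\le x\le1$ and all heights to $[0,1/2]$. A point is either on a given line, in which case it counts as above it, or at vertical distance at least $2^{-O(w)}$ from it. Move each point slightly upward, and toward the middle of the slab by half as much. This preserves the answers, and for some $W=O(w)$ it ensures
$$2^{-W}\le x\le1-2^{-W},\qquad 2^{-W}<|y-\ell(x)|\le1$$
for every point $(x,y)$ and input line $\ell$.

Let $D$ be the least power of two with $D\ge2\log m+2$, and let $h=\lceil2W/D\rceil$. Then $Dh=O(w)$.

By symmetry we consider only points with $x\le1/2$. Use binary search to divide them into $O(D)$ classes of the form $2^{-h}\xi\le x\le\xi$, with $\xi\le1/2$. Treat each class separately, replacing $x$ by $x/\xi$. Now every point has $x\in[2^{-h},1]$, and the lines do not cross over $[0,2]$.

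For an affine function $\delta$, let $\|\delta\|$ be the sum of the absolute values of its two coefficients. If $\delta$ is a multiple of the difference of two input lines, then it does not change sign on $[0,2]$. Thus $|\delta(x)|=(1-x/2)|\delta(0)|+(x/2)|\delta(2)|$, which gives
$$\|\delta\|\le2^{h+2}|\delta(x)|\qquad\text{for }x\in[2^{-h},1]. \tag{2}$$

### The search tree

A node $u$ stores a range $I_u$ of candidate lines, a counter $j_u$ and a reference input line $\rho_u$. The root has all lines, counter $0$ and any reference line. The *residual* of a point at $u$ is
$$z_u=2^{j_uh}(y-\rho_u(x)).$$

If $I_u$ is empty, the only move is an idle move, which is always legal and changes nothing. Otherwise let $\lambda$ be the median of $I_u$. There are three moves.

- *Above* is legal if $y>\lambda(x)$. It keeps only the candidates above $\lambda$.
- *Below* is legal if $y<\lambda(x)$. It keeps only the candidates below $\lambda$.
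- *Zoom* is legal if $|y-\lambda(x)|\le2^{-(j_u+1)h}$. It increments the counter and makes $\lambda$ the reference line.

Build this tree to depth $D$, in time $m^{O(1)}$.

Along any legal path, $|z_u|\le1$. Such a path has fewer than $W/h\le D/2$ zooms, and at most $\log m+1\le D/2$ above or below moves. So every legal path of length $D$ ends with no candidates, and its last node determines the answer.

Suppose $v$ is $e\ge1$ steps below $u$ on a legal path. Then
$$z_v=2^{(j_v-j_u)h}z_u+\delta_{uv}(x),\qquad\text{where }\delta_{uv}=2^{j_vh}(\rho_u-\rho_v). \tag{3}$$
Since both residuals are at most $1$ in absolute value, $|\delta_{uv}(x)|\le2^{eh+1}$. By (2), $\|\delta_{uv}\|\le2^{5eh}$.

### Traversal

For $d$ a power of two, the procedure $\mathrm{Walk}(u,d)$ receives points that have legally reached $u$. Each point is given by approximations of $x$ and $z_u$, with error at most $2^{-16dh}$ and with $16dh+1$ fractional bits. For each point, the procedure returns a legal path of length $d$ starting at $u$. The top-level call is $\mathrm{Walk}(\text{root},D)$.

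Within a call, the coefficients of affine functions are rounded to error at most $2^{-16dh}$. This adds at most $3\cdot2^{-16dh}$ to the error of an evaluation.

**Case $d=1$.** If $I_u$ is empty, return the idle move. Otherwise put $\delta=2^{j_uh}(\rho_u-\lambda)$ and
$$z'=2^{j_uh}(y-\lambda(x))=z_u+\delta(x).$$

If $\|\delta\|>2^{h+2}$, then $|\delta(x)|>1$ by (2). So $z'$ has the sign of $\delta$ for every point, and this sign gives a legal move.

Otherwise we can evaluate $z'$ with error at most $2^{-16h}(2^{h+2}+4)\le2^{-h-1}$. Choose *above* if the estimate exceeds $2^{-h-1}$, *below* if it is less than $-2^{-h-1}$, and *zoom* otherwise. In each case the move is legal.

**Case $d=2e$.**

1. Truncate copies of the approximations to $16eh+1$ fractional bits, and call $\mathrm{Walk}(u,e)$.
2. Group the original approximations by the node $v$ reached.
3. In each nonempty group, evaluate $z_v$ by (3). Truncate $x$ and $z_v$ to $16eh+1$ fractional bits, and call $\mathrm{Walk}(v,e)$.
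4. Undo the grouping and concatenate the two paths of each point.

The evaluation in step 3 has error at most $2^{-32eh}(2^{eh}+2^{5eh}+3)\le2^{-16eh-1}$. Truncation adds at most $2^{-16eh-1}$. So all recursive calls receive the required accuracy, and correctness follows by induction.

### Running time

In a call with parameter $d$, all numbers and paths have $O(dh)$ bits. Give each point a field of $C'dh$ bits, for a sufficiently large constant $C'$. Then $g=D/d$ points fit in a block of $C'Dh=O(w)$ bits, which we treat as one word. Signed numbers are stored with an offset.

All points of a group use the same coefficients. So affine evaluation, comparison with a constant, and truncation take $O(1)$ time per block. After truncation, two blocks can be interleaved into one with fields of half the width. This takes $O(1)$ time and can be undone in $O(1)$ time.

A path of length $e$ is a label of $2e=d$ bits. Steps 2 and 4 therefore take $O(\log D)$ time per block, plus $2^{O(gd)}=2^{O(D)}=m^{O(1)}$ time.

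For each $d$, a point takes part in $D/d$ calls with parameter $d$, and each costs it $O((d/D)\log D)$. Summing over the $1+\log D$ values of $d$ gives $O(\log^2D)$ per point.

There is at most one call for each pair $(u,d)$. So all additive costs total $m^{O(1)}$, including the cost of padding incomplete blocks with duplicate points. This proves the bound $O(n(\log\log m)^2+m^c)$.

Finally, apply this algorithm to $\lceil m^{1/(2c)}\rceil$ evenly spaced segments, and recurse in each gap that contains points. Subproblems with $O(1)$ segments are solved directly. The recursion has depth $O(\log\log m)$, so each point costs $O((\log\log m)^3)$.

A subproblem with $m'$ segments has additive cost $O(\sqrt{m'})$. Charge $O(1/\sqrt{m'})$ to each of its segments. The subproblems containing a given segment shrink at least geometrically, so that segment is charged $O(1)$ in total. This proves Theorem 3. ∎

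## 8. What remains open

Corollary 2 determines the query time as a function of $n$. As a function of $w$ alone, the optimal query time with near-linear space now lies between $\Omega((w/\log w)^{1/3})$ and $O((w/\log w)^{1/2})$. It is therefore polynomial in $w$, but we do not determine the exponent. We also leave open whether offline point location is as easy as integer sorting.
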